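\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\begin{document}

\title[Jets and singularities in mixed characteristic]{Jets and singularities of local complete intersections in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14E18, 14B05. Secondary: 14G45, 13A35.}

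\begin{abstract}
We extend Musta\c{t}\u{a}'s theorem on jet schemes to mixed characteristic. A flat local complete intersection over a $p$-adic ring, with integral special fiber, has irreducible Greenberg transforms over all finite extensions if and only if this fiber is canonical. Using jets whose coefficient ring is allowed to vary, we also prove precise inversion of adjunction for local complete intersections in mixed characteristic, in every dimension and for every prime.
\end{abstract}

\maketitle

\section*{Introduction}

Throughout, $\kk$ is an algebraically closed field of characteristic $p>0$ and $W$ is its ring of Witt vectors. Let $\Lambda$ be the ring of integers of a finite extension of $W[1/p]$, with uniformiser $\pi$, and let $X$ be a $\Lambda$-scheme of finite type. The set $X(\Lambda/\pi^{m+1})$ is the set of points of a $\kk$-scheme $\Gr_m(X)$, the $m$-th Greenberg transform of $X$ \cite{Gr}. These schemes are the arithmetic counterparts of jet schemes. Over a field, the jet schemes of a local complete intersection detect its singularities.

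\begin{thm}[\cite{Mu}, \cite{EM}, \cite{IR}]
A normal local complete intersection variety over an algebraically closed field is canonical (resp.\ log canonical) if and only if all its jet schemes are irreducible (resp.\ equidimensional).
\end{thm}

Greenberg transforms carry a theory of motivic integration \cite{Sebag}. For local complete intersections over $\mathbb{Z}$, Aizenbud and Avni \cite{AA} related their point counts to the singularities of the generic fiber. Here the prime $p$ is fixed and arbitrary, and we obtain the full analogue of the above statement (see Theorem \ref{thm-green}, and Subsection \ref{ss-def} for the definitions).

\begin{thm}\label{intro-green}
Let $X$ be a local complete intersection, flat over $\Lambda$, whose special fiber $Y$ is integral. The following are equivalent.
\begin{enumerate}
\item The pair $(X,Y)$ is purely log terminal along $Y$.
\item The variety $Y$ is canonical.
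\item The scheme $\Gr_m(X_{\Lambda'})$ is irreducible for all $m$ and all finite extensions $\Lambda'$ of $\Lambda$.
\end{enumerate}
For $Y$ reduced and equidimensional, the same holds with ``log canonical'' in {\rm (1)} and {\rm (2)} and ``equidimensional'' in {\rm (3)}.
\end{thm}

\begin{cor}
If $Y$ is Frobenius split (resp.\ integral and $F$-rational), then all $\Gr_m(X)$ are equidimensional (resp.\ irreducible).
\end{cor}

The extensions $\Lambda'$ cannot be omitted (see Example \ref{ex-cusp}). The equivalence of (1) and (2) is a special case of our second result, which gives the precise inversion of adjunction predicted by Shokurov and Koll\'ar for local complete intersections in mixed characteristic (see Theorem \ref{thm-ia}).

\begin{thm}\label{intro-ia}
Let $X$ be a reduced local complete intersection of finite type over $W$ and let $H\subset X$ be a reduced effective Cartier divisor. Let $Z\subset H\otimes_W\kk$ be a nonempty closed subset which is nowhere dense in $H$, and let $\fa$ be an $\mathbb{R}$-ideal on $X$ vanishing on no component of $H$. Then
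$$\mld_Z(X,\cO_X(-H)\cdot\fa)=\mld_Z(H,\fa|_H).$$
\end{thm}

Over a field of characteristic zero, this equality is due to Ein, Musta\c{t}\u{a} and Yasuda \cite{EMY} for smooth $X$ and to Ein and Musta\c{t}\u{a} \cite{EM} for local complete intersections. Their method was carried over to fields of positive characteristic by Z.~Zhu \cite{ZZhu} and by Ishii and Reguera \cite{IR}. In mixed characteristic, the results known to us are of two kinds. Some use resolution of singularities or the minimal model program and concern small dimensions (see \cite{Ko}, \cite{BMP1}). The others use perfectoid methods and need a stronger assumption on $H$, such as $F$-regularity \cite{MSTWW}, $F$-purity \cite{BMP2} or their perfectoid analogues. Canonical singularities need not be $F$-pure (see Example \ref{ex-fermat}). On the other hand, we say nothing about schemes which are not local complete intersections.

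Here is an outline of the argument. The points of $X$ over a fixed ring $\Lambda$ are too few to see all divisors over $X$. We therefore let the ring vary: an arc is a point of $X$ over any complete discrete valuation ring with a chosen uniformiser $t$, and the digits of $p$ in base $t$ are among its coordinates. Ramified extensions are parametrised in a similar way in Serre's mass formula \cite{Serre}, and families of rings joining $W$ to $\kk[[t]]$ were used by Bando \cite{Bando} for affine Grassmannians. With this definition, the jets at a regular point form an affine space, whether or not the point is smooth over $W$. We deduce that these jets compute minimal log discrepancies (Theorem \ref{thm-formula}). The plan of this deduction is that of \cite{EM}, with resolution of singularities replaced by a variant of N\'eron's smoothening process \cite[Chapter 3]{BLR}. Both theorems then follow from dimension estimates.

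\section{Absolute jets}

This section introduces our jet spaces. From now on, schemes denoted by $X$, $Y$, $H$ or $A$ are separated and of finite type over $W$. This includes $\Lambda$-schemes and $\kk$-schemes. We set $X_0=X\otimes_W\kk$. All our questions are local along $X_0$, and we say that $X$ has dimension $d$ if $\dim\cO_{X,x}=d$ for every closed point $x\in X_0$.

\subsection{Expansions}

Let $B$ be a perfect $\kk$-algebra and write $[b]\in W(B)$ for the Teichm\"uller lift of $b\in B$. For $\alpha\in B^m$, set
$$R_m(\alpha)=W(B)[t]\Big/\Big(p-\sum_{j=1}^m[\alpha_j]t^j,\ t^{m+1}\Big).$$

\begin{lemma}\label{lem-digits}
Let $g\in tW(B)[t]$ and $R=W(B)[t]/(p-g,t^{m+1})$.
\begin{enumerate}
\item Every element of $R$ has a unique expansion $\sum_{j=0}^m[b_j]t^j$ with $b_j\in B$.
\item There is a unique $\alpha\in B^m$ for which a morphism of $W(B)[t]$-algebras $R\to R_m(\alpha)$ exists. This morphism is an isomorphism.
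\end{enumerate}
\end{lemma}

\begin{proof}
The ring $W(B)[t]/(p-g)$ reduces to $B$ modulo $t$. Moreover $t$ is not a zero divisor in it: if $tu=(p-g)v$, then $t$ divides $v$ because $W(B)$ has no $p$-torsion. This gives (1). A morphism of $W(B)[t]$-algebras between two rings of this form preserves expansions, so it is bijective. Hence $\alpha$ must be given by the expansion of $p$ in $R$. For this $\alpha$ there is an obvious morphism $R_m(\alpha)\to R$, and we take its inverse.
\end{proof}

We call the $b_j$ the \emph{digits} of the element. They are functorial in $B$.

\subsection{Jets and arcs}\label{ss-jets}

\begin{defn}
An \emph{$m$-jet} of $X$ over $B$ is a pair $(\alpha,\gamma)$, where $\alpha\in B^m$ and $\gamma:\Spec R_m(\alpha)\to X$ is a $W$-morphism. The set of these jets is denoted by $J_m(X)(B)$. The \emph{center} of a jet is the point of $X_0(B)$ obtained by setting $t=0$.
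\end{defn}

By Lemma \ref{lem-digits}, the functor $J_m(\A^N_W)$ is the perfection of an affine space. Its coordinates are the $\alpha_j$ and the digits of the $N$ coordinate functions. Passing to an open subscheme restricts the center, and passing to a closed subscheme imposes the vanishing of the digits of its equations. Thus $J_m(X)$ is represented by a perfect scheme which is perfectly of finite type over $\kk$, and it is functorial in $X$. Morphisms of such schemes are locally perfections of morphisms of $\kk$-schemes of finite type (see \cite[Appendix A]{XZhu}). Perfection does not change the topology, so the usual results on dimension and constructible sets apply. We identify constructible sets with their sets of $\kk$-points.

If $X$ is a $\kk$-scheme, then $\alpha=0$ for every jet and $J_m(X)$ is the perfection of the usual jet scheme.

An \emph{arc} of $X$ is an element of $J_\infty(X)=\varprojlim J_m(X)(\kk)$. Equivalently, it consists of a complete discrete valuation ring $V$ over $W$ with residue field $\kk$, a uniformiser $t$ of $V$ and a point $\gamma\in X(V)$. The \emph{order} $\ord_\gamma\fb$ of an ideal $\fb$ is the valuation of $\gamma^*\fb$. For an $m$-jet it is defined in the same way and lies in $[0,m+1]$. The condition $\ord\fb\geq e$ is closed.

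For $b\in B$, the substitution $t\mapsto[b]t$ defines a morphism $R_m(\alpha)\to R_m(\alpha')$ with $\alpha'_j=b^j\alpha_j$. This gives an action of the multiplicative monoid $\A^1$ on $J_m(X)$ which multiplies all $j$-th digits by $b^j$. The element $0$ sends a jet with center $x$ to the \emph{constant jet} at $x$, which kills the maximal ideal of $x$. In particular, every irreducible component of a closed stable subset of $J_m(X)$ contains a constant jet.

\subsection{Regular schemes}

In this subsection $A$ is regular of dimension $n$.

\begin{lemma}\label{lem-reg}
Let $z_1,\dots,z_n$ be regular parameters at a closed point $x\in A_0$. The digits of the $z_i$ identify the fiber of $J_m(A)$ over $x$ with the perfection of $\A^{mn}$.
\end{lemma}

\begin{proof}
The completed local ring at $x$ is a quotient of $W[[z_1,\dots,z_n]]$ in which $p=f(z)$ for some series $f\in(z_1,\dots,z_n)$. Since $W[[z]]/(p-f)$ is regular of dimension $n$, it is equal to this completed local ring. A jet centered at $x$ therefore consists of $\alpha$ and of elements $z_i(t)=\sum_{j=1}^m[b_{ij}]t^j$ such that $p=f(z(t))$ in $R_m(\alpha)$. Apply Lemma \ref{lem-digits} with $g=f(z(t))$ modulo $t^{m+1}$. For every choice of the $b_{ij}$, exactly one $\alpha$ satisfies this condition.
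\end{proof}

Hence every jet of $A$ over $\kk$ extends to an arc, and the fibers of $J_{m+1}(A)\to J_m(A)$ have dimension $n$. A \emph{cylinder} is the inverse image $C\subset J_\infty(A)$ of a constructible set $C_m\subset J_m(A)$, for some level $m$. Its codimension
$$\codim C=(m+1)n-\dim C_m$$
does not depend on the level.

\begin{cor}\label{cor-codim}
Let $Z\subset A_0$ be a regular irreducible closed subscheme of codimension $r$ in $A$, with ideal $(z_1,\dots,z_r)$, and let $n_1,\dots,n_r\geq1$. The cylinder defined by $\ord z_i\geq n_i$ for all $i$ has codimension $\sum n_i$. This remains true if some of the inequalities are replaced by equalities.
\end{cor}

\begin{proof}
The center varies in $Z$, which has dimension $n-r$. For $m$ large, Lemma \ref{lem-reg} shows that the $m$-jets with a given center form a set of dimension $mn-\sum(n_i-1)$.
\end{proof}

\begin{lemma}\label{lem-blow}
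Let $\rho:A'\to A$ be the blow-up of a subscheme $Z$ as above, with $r\geq1$, and let $q\geq1$. Then $\rho$ induces a bijection between the arcs of $A'$ and the arcs of $A$ on which the ideal of $Z$ has order $q$. Under this bijection cylinders correspond to cylinders, and
$$\codim\rho(C')=\codim C'+(r-1)q.$$
\end{lemma}

\begin{proof}
The bijection comes from the universal property of the blow-up, and inverse images of cylinders are cylinders. Let $m\geq q$ and let $(\alpha,\gamma)$ be an $m$-jet of order $q$ along $Z$, say with $\ord z_1=q$. Its lifts to $A'$ lie in the chart $\cO_A[u_2,\dots,u_r]/(z_1u_i-z_i)$. They are given by the solutions of $z_1u_i=z_i$ in $R_m(\alpha)$. These equations determine $u_i$ modulo $t^{m+1-q}$ and leave its last $q$ digits free. So the lifts form a set of dimension $(r-1)q$, and they all have the same $(m-q)$-jet. For $m$ large, $C'_m$ is therefore a union of such fibers. Then $\rho(C')$ is the cylinder over the constructible set $\rho(C'_m)$, of dimension $\dim C'_m-(r-1)q$.
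\end{proof}

We call \emph{elementary} a morphism $A'\to A$ which is a finite composition of open immersions and of blow-ups as in the lemma. Then $A'$ is regular of dimension $n$. The relative canonical divisor is $K=\sum(r_i-1)E_i$, where $E_i$ is the inverse image in $A'$ of the $i$-th center and $r_i$ is the codimension of this center. Outside the support of $K$, the morphism is an open immersion.

\section{Discrepancies}

In this section we fix the terminology on singularities and attach cylinders to divisors. The scheme $X$ is a reduced local complete intersection of dimension $d$. Its canonical sheaf $\omega_X$ relative to $W$ is invertible.

\subsection{Definitions}\label{ss-def}

A \emph{divisor over $X$} is a prime divisor $F$ on a normal scheme $X'$ mapping birationally to an irreducible component of $X$. Its \emph{center} is the closure of its image. We only consider divisors whose center is contained in $X_0$. A local generator of $\omega_X$ is a rational section of $\omega_{X'}$, and the \emph{log discrepancy} $a(F)$ is $1$ plus its order along $F$.

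An \emph{$\mathbb{R}$-ideal} is a finite formal product $\fa=\prod\fa_i^{\lambda_i}$, where $\lambda_i\in\mathbb{R}_{\geq0}$ and the ideals $\fa_i$ vanish on no component of $X$. We set $a(F;\fa)=a(F)-\sum\lambda_i\ord_F\fa_i$.

\begin{defn}
Let $Z\subset X_0$ be closed, nonempty and nowhere dense in $X$. The \emph{minimal log discrepancy} $\mld_Z(X,\fa)$ is the infimum of the numbers $q\,a(F;\fa)$, where $q\geq1$ is an integer and $F$ has its center in $Z$.
\end{defn}

This is the infimum of the $a(F;\fa)$, with the usual convention that a negative value is replaced by $-\infty$.

A reduced local complete intersection $Y$ over $\kk$ is \emph{log canonical} (resp.\ \emph{canonical}) if $a(F)\geq0$ (resp.\ $a(F)\geq1$) for all divisors $F$ over $Y$. We do not require normality in the first case, where one also says semi-log canonical. Assume that $Y\subset X_0$ is a reduced Cartier divisor of $X$. The pair $(X,Y)$ is \emph{log canonical} (resp.\ \emph{purely log terminal}) \emph{along $Y$} if $a(F;\cO_X(-Y))\geq0$ (resp.\ $>0$) for all $F$ whose center is a nowhere dense subset of $Y$. The only other divisors centered in $Y$ are its components, for which this number is $0$.

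We shall use a classical result of Zariski (see \cite[Lemma 2.22]{Ko}).

\begin{prop}\label{prop-zar}
Let $F$ be a divisor over an integral scheme of finite type over $W$. Blow up the reduced center of $F$ and iterate. After finitely many steps, the local ring at the generic point of the center is the valuation ring of $F$.
\end{prop}

\subsection{Arcs close to a divisor}\label{ss-close}

Assume that $X$ is defined by $f=(f_1,\dots,f_c)$ in a regular scheme $A$ of dimension $n=d+c$. Let $A'\to A$ be elementary, with relative canonical divisor $K$. Let $X'\subset A'$ be a regular irreducible closed subscheme of codimension $c$ which maps into $X$ and is not contained in the support of $K$. Then $X'$ is birational to a component of $X$. Let $F\subset X'_0$ be a prime divisor of $X'$.

We freely shrink $A'$ around the generic point of $F$. We may thus assume that $X'$ is defined by $g=(g_1,\dots,g_c)$, that $F$ is regular and defined by $(g,u)$, and that $f=Mg$ for a square matrix $M$. Since $X$ is reduced, $\det M$ is nonzero on $X'$. Set
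$$\kappa=\ord_F(K|_{X'}),\qquad b=\ord_F(\det M|_{X'}).$$
If $\fb$ is an ideal on $A'$ which is nonzero on $X'$, we may also assume that $\fb+(g)=(u^{\ord_F\fb})+(g)$. Every arc of $A'$ centered on $F$ with $\ord u=q$ then satisfies
\begin{equation}\label{eq-min}
\min(\ord\fb,\ \ord g)=\min(q\ord_F\fb,\ \ord g).
\end{equation}
Here the order of a tuple is that of the ideal it generates.

\begin{lemma}\label{lem-close}
We have $a(F)=1+\kappa-b$. Furthermore, after shrinking $A'$, the following holds for all $q\geq1$ and all $m$ with $m+1>2qb$. The arcs of $A'$ satisfying
$$\ord u=q,\qquad\ord g>qb,\qquad\ord f\geq m+1$$
form a cylinder $S$ of codimension $c(m+1)+q(1-b)$, on which $\ord g\geq m+1-qb$.
\end{lemma}

\begin{proof}
By adjunction, $\omega_X$ is generated by $\eta\otimes(f_1\wedge\dots\wedge f_c)^{-1}$, where $\eta$ generates $\omega_A$. The sheaf $\omega_{X'}$ is described in the same way using $g$. On $X'$, the section $\eta$ of $\omega_{A'}$ has order $\kappa$ along $F$, and $f_1\wedge\dots\wedge f_c=\det M\cdot g_1\wedge\dots\wedge g_c$. This gives the first assertion.

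Put $M$ in Smith normal form over the discrete valuation ring $\cO_{X',F}$ and lift the two changes of basis. After shrinking $A'$ and multiplying $f$ and $g$ by invertible matrices, we get
$$f_j=u^{b_j}g_j+Q_j,\qquad Q_j\in(g)^2,\qquad\textstyle\sum b_j=b.$$
We claim that $S$ is defined by $\ord u=q$ and $\ord g_j\geq m+1-qb_j$ for all $j$. An arc satisfying these conditions lies in $S$, because $m+1-qb>qb$ and $2(m+1-qb)>m+1$. Conversely, take an arc in $S$ and set $\nu=\ord g$. We may assume that $\nu$ is finite. Choose $j$ with $\ord g_j=\nu$. Since $qb_j+\nu<2\nu$, we get $m+1\leq\ord f_j=qb_j+\nu<2\nu$. So all the $Q_i$ have order at least $m+1$, and so do all the $u^{b_i}g_i$. This proves the claim, and we conclude by Corollary \ref{cor-codim}.
\end{proof}

\section{The dimension formula}

In this section we express minimal log discrepancies in terms of jets. We keep $X$, $Z$ and $\fa$ as in Subsection \ref{ss-def}. For a tuple of integers $e=(e_i)$ with $0\leq e_i\leq m+1$, let $J_m(X;Z,e)$ be the set of $m$-jets centered in $Z$ such that $\ord\fa_i\geq e_i$ for all $i$. It is closed and stable under $\A^1$. We write $J_m(X;Z)$ when there is no ideal.

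\begin{thm}\label{thm-formula}
We have
$$\mld_Z(X,\fa)=\inf_{m,e}\Big\{(m+1)d-\dim J_m(X;Z,e)-\sum\lambda_ie_i\Big\},$$
where the infimum runs over the pairs $(m,e)$ such that $J_m(X;Z,e)$ is nonempty.
\end{thm}

The two inequalities follow at once from Propositions \ref{prop-one} and \ref{prop-two} below. When $X$ is embedded in a scheme $A$, we also write $\fa_i$ for the inverse image of this ideal in $\cO_A$.

\subsection{From divisors to jets}

\begin{prop}\label{prop-one}
Let $F$ be a divisor over $X$ with center in $Z$, let $q\geq1$ and set $e_i=q\ord_F\fa_i$. For $m$ large, we have $(m+1)d-\dim J_m(X;Z,e)\leq q\,a(F)$.
\end{prop}

\begin{proof}
We may replace $X$ by an open subset meeting the center of $F$. So we assume that $X$ is defined by $c$ equations in a regular scheme $A$ of dimension $d+c$. Shrink $A$ so that the center is as in Corollary \ref{cor-codim}, blow it up and iterate. We apply Proposition \ref{prop-zar} to the component of $X$ over which $F$ lies. It shows that we reach the situation of Subsection \ref{ss-close}, with $X'$ the strict transform of this component.

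Let $S$ be the cylinder of Lemma \ref{lem-close}. For $m$ large, \eqref{eq-min} shows that on $S$ the ideal $\fa_i$ has order $e_i$ and the divisor $E_i$ has order $q\ord_F(E_i|_{X'})$. By Lemma \ref{lem-blow}, the image of $S$ in $J_\infty(A)$ is a cylinder of codimension
$$c(m+1)+q(1-b)+q\kappa=c(m+1)+q\,a(F).$$
It is contained in the cylinder over $J_m(X;Z,e)\subset J_m(A)$, whose codimension is $(m+1)(d+c)-\dim J_m(X;Z,e)$.
\end{proof}

\subsection{From jets to divisors}

\begin{prop}\label{prop-two}
Assume that $J_{m_0}(X;Z,e)$ is nonempty and set
$$\varphi=(m_0+1)d-\dim J_{m_0}(X;Z,e).$$
There exist a divisor $F$ over $X$ with center in $Z$ and an integer $q\geq1$ such that $q\,a(F)\leq\varphi$ and $q\ord_F\fa_i\geq e_i$ for all $i$.
\end{prop}

\begin{proof}
\emph{Step 1: an arc on $X$.} Let $T$ be a component of $J_{m_0}(X;Z,e)$ of maximal dimension. It contains the constant jet at a closed point $x\in Z$, and we may shrink $X$ around $x$. If some component of $X$ through $x$ is flat over $W$, we choose such a component and embed $X$ in an open subset $A$ of $\A^N_W$. Otherwise $X$ is a $\kk$-scheme near $x$. In that case we choose any component through $x$ and embed $X$ in an open subset $A$ of $\A^N_\kk$. In both cases we may assume that $A$ has dimension $n=d+c$ with $c\geq1$ and that $X$ is defined by $f=(f_1,\dots,f_c)$.

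The chosen component is generically smooth over $W[1/p]$ or over $\kk$. So there are coordinate derivations $\partial_1,\dots,\partial_c$ such that $\Delta=\det(\partial_if_j)$ is nonzero on it. Since $d\geq 1$, there is a one-dimensional integral quotient of $\cO_{X,x}$ in which $\Delta$ is nonzero. Normalising a component of its completion, we get an arc $\gamma$ of $X$ centered at $x$ on which $\Delta$ has finite order. After adjoining an $(m_0+1)$-th root of the uniformiser, the $m_0$-jet of $\gamma$ is constant, so it lies in $T$. Set
$$w=\ord_\gamma\Delta,\qquad\sigma=|\varphi|+(2c+1)w,$$
and fix an integer $m>(4n+2)\sigma+m_0$.

\smallskip
\emph{Step 2: a cylinder in $A$.} The inverse image of $T$ in $J_m(A)$ is the product of $T$ with an affine space of dimension $(m-m_0)n$. In it, $J_m(X)$ is defined by $(m-m_0)c$ equations. A component of this locus through the $m$-jet of $\gamma$ therefore has dimension at least $(m+1)d-\varphi$, and $\ord\Delta\leq w$ on a dense open subset of it. We obtain a nonempty cylinder $C\subset J_\infty(A)$ with
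$$\codim C\leq c(m+1)+\varphi.$$
Its arcs are centered in $Z$ and satisfy $\ord f\geq m+1$, $\ord\fa_i\geq e_i$ and $\ord\Delta\leq w$.

\smallskip
\emph{Step 3: smoothening.} We construct by induction elementary morphisms $A^{(s)}\to A$ and nonempty cylinders $C^{(s)}\subset J_\infty(A^{(s)})$ mapping into $C$. On $A^{(s)}$ we also construct functions $g=(g_1,\dots,g_c)$ and derivations $\partial_1,\dots,\partial_c$, together with integers $l_s>w\geq w_s$, such that
\begin{equation}\label{eq-ind}
\ord g\geq l_s\quad\text{and}\quad\ord\det(\partial_ig_j)\leq w_s\quad\text{on }C^{(s)}.
\end{equation}
We start with $A$, $C$, $g=f$, $l_0=m+1$ and $w_0=w$.

At stage $s$ we first make some reductions which do not change $\codim C^{(s)}$. Take a large level $L\geq\codim C^{(s)}$. Replace $C^{(s)}_L$ by an irreducible locally closed subset of maximal dimension, and let $Z_s$ be the closure of its set of centers. It is irreducible, $g$ vanishes on it, and its codimension $r_s$ in $A^{(s)}$ is positive. Shrinking $A^{(s)}$ around its generic point, we may assume that $Z_s$ is regular and that its ideal $I$ has $r_s$ generators. By Corollary \ref{cor-codim} and the choice of $L$, the order of $I$ is not larger than $L$ on all of $C^{(s)}$. Passing to a dense open subset of $C^{(s)}_L$, we may assume that this order is a constant $q_s\geq1$, attained by a fixed generator $z$ of $I$. The centers of the arcs of $C^{(s)}$ remain dense in $Z_s$.

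Consider the classes of the $g_j$ in $I/I^2$ at the generic point of $Z_s$. There are two cases.

\begin{itemize}
\item \emph{Singular case: they are linearly dependent.} After shrinking and multiplying $g$ by an invertible matrix, we have $g_c\in I^2$. Modulo $(g)$ this multiplies $\det(\partial_ig_j)$ by a unit, so \eqref{eq-ind} is preserved. Now $\det(\partial_ig_j)\in I$, hence $q_s\leq w_s$.
\item \emph{Regular case: they are linearly independent.} After shrinking, the $g_j$ are part of a system of $r_s$ generators of $I$. In particular $r_s\geq c$.
\end{itemize}

We stop if we are in the regular case and $r_s\leq c+1$. Otherwise, let $A^{(s+1)}$ be the chart of the blow-up of $Z_s$ on which $z$ generates $I$, and let $C^{(s+1)}$ be the lift of $C^{(s)}$. The derivations $\partial'_i=z\partial_i$ extend to this chart. Set $g'_j=g_j/z$, except that $g'_c=g_c/z^2$ in the singular case. We have
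$$\partial'_i(g_j/z^\nu)=z^{1-\nu}\partial_ig_j-\nu(\partial_iz)\,g_j/z^\nu.$$
So modulo $(g')$, the determinant $\det(\partial'_ig'_j)$ equals $\det(\partial_ig_j)/z$ in the singular case and $\det(\partial_ig_j)$ in the regular case. We set
$$(l_{s+1},w_{s+1})=\begin{cases}(l_s-2q_s,\ w_s-q_s)&\text{in the singular case,}\\(l_s-q_s,\ w_s)&\text{in the regular case.}\end{cases}$$
Then \eqref{eq-ind} holds at stage $s+1$, provided that $l_{s+1}>w$.

To check this, set $\delta_s=\codim C^{(s)}-cl_s$, so that $\delta_0\leq\varphi$. By Lemma \ref{lem-blow}, a singular step gives $\delta_{s+1}\leq\delta_s+2cq_s$. In the regular case, Corollary \ref{cor-codim} gives
\begin{equation}\label{eq-delta}
\delta_s\geq(r_s-c)q_s.
\end{equation}
A regular step has $r_s\geq c+2$ and $\delta_{s+1}=\delta_s-(r_s-c-1)q_s$, hence $0\leq\delta_{s+1}\leq\delta_s-q_s$. Consider the steps performed so far, including the present one. The sum of the $q_i$ over the singular steps is at most $w$. The sum over the regular steps is therefore at most $|\varphi|+2cw$. Thus
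\begin{equation}\label{eq-bound}
\sum_{i\leq s}q_i\leq\sigma,\qquad\delta_{s+1}\leq\sigma,\qquad l_{s+1}\geq m+1-2\sigma>4n\sigma+m_0+1.
\end{equation}
In particular $l_{s+1}>w$, and the process stops after at most $\sigma$ steps.

\smallskip
\emph{Step 4: the divisor.} Let $s$ be the stage at which we stop and set $A'=A^{(s)}$ and $q=q_s$. We have $\delta_s\leq\sigma$ and $l_s>4n\sigma+m_0+1$, by \eqref{eq-bound} or directly if $s=0$. After shrinking, the subscheme $X'$ defined by $g$ is regular and irreducible of codimension $c$. By construction $f=Mg$, where $\det M$ has order at most $(c+1)\sigma$ on $C^{(s)}$. On $C^{(s)}$ the relative canonical divisor $K$ has order
$$\sum_{i<s}(r_i-1)q_i\leq n\sigma<l_s.$$
Hence its equation does not lie in $(g)$, so $X'$ is not contained in its support and is birational to a component of $X$. Since $Z_s$ maps into $Z$, which is nowhere dense in $X$, we have $Z_s\neq X'$. So $r_s=c+1$ and $F=Z_s$ is a prime divisor of $X'$ with center in $Z$.

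We are in the situation of Subsection \ref{ss-close}, and shrinking $A'$ as we did there does not change $\codim C^{(s)}$. By \eqref{eq-delta} we have $q\leq\sigma<l_s$, so $\ord u=q$ on $C^{(s)}$. Applying \eqref{eq-min} to $K$, to $\det M$ and to $\fa_i$, we get
$$q\kappa=\sum_{i<s}(r_i-1)q_i,\qquad qb\leq(c+1)\sigma,\qquad q\ord_F\fa_i\geq e_i.$$
In particular $m+1>2qb$ and $l_s>qb$, so $C^{(s)}$ is contained in the cylinder $S$ of Lemma \ref{lem-close}. Together with Lemma \ref{lem-blow}, this gives
$$c(m+1)+q(1-b)\leq\codim C^{(s)}=\codim C-q\kappa\leq c(m+1)+\varphi-q\kappa.$$
Since $a(F)=1+\kappa-b$, we obtain $q\,a(F)\leq\varphi$.
\end{proof}

\section{Inversion of adjunction}

In this section we deduce Theorem \ref{intro-ia} from the dimension formula.

\begin{thm}\label{thm-ia}
Let $X$ be a reduced local complete intersection and let $H\subset X$ be a reduced effective Cartier divisor. Let $Z\subset H_0$ be closed, nonempty and nowhere dense in $H$. Let $\fa$ be an $\mathbb{R}$-ideal on $X$ vanishing on no component of $H$. Then
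$$\mld_Z(X,\cO_X(-H)\cdot\fa)=\mld_Z(H,\fa|_H).$$
\end{thm}

\begin{proof}
The statement is local, so we may assume that $X$ has dimension $d$. For $0\leq h\leq m+1$, let $T_h\subset J_m(X;Z,e)$ be the set of jets having order at least $h$ along $H$. Then $T_{m+1}=J_m(H;Z,e)$. Locally, $T_{m+1}$ is defined in $T_h$ by the vanishing of $m+1-h$ digits. It meets every component of $T_h$, because such a component contains a constant jet centered in $Z\subset H$. Therefore $\dim T_{m+1}\geq\dim T_h-(m+1-h)$, that is
$$(m+1)(d-1)-\dim J_m(H;Z,e)\leq(m+1)d-\dim T_h-h.$$
Equality holds for $h=m+1$. Subtract $\sum\lambda_ie_i$, take the infimum over $m$, $e$ and $h$, and apply Theorem \ref{thm-formula} to $H$ and to $X$.
\end{proof}

The dimension formula also gives, for local complete intersections, Shokurov's conjectural characterisation of regular points.

\begin{cor}
Let $X$ be a reduced local complete intersection of dimension $d\geq1$ and let $x\in X_0$ be a closed point of embedding dimension $v$. Then $\mld_x(X)\leq2d-v$. In particular $\mld_x(X)\leq d$, with equality if and only if $X$ is regular at $x$.
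\end{cor}

\begin{proof}
Embed $X$ locally in a regular scheme. In the coordinates of Lemma \ref{lem-reg}, the digit of index $1$ of a function vanishing at $x$ is its linear part. So $J_1(X;x)$ is the Zariski tangent space, of dimension $v$, and we take $m=1$ in Theorem \ref{thm-formula}. If $x$ is regular, then $\dim J_m(X;x)=md$ for all $m$ and the infimum is $d$.
\end{proof}

\section{Greenberg transforms}

In this section $X$ is a local complete intersection, flat over $\Lambda$, whose special fiber $Y=X\otimes_\Lambda\kk$ is reduced of pure dimension $d$. Then $X$ has dimension $d+1$ and is reduced near $Y$, so we may assume that it is reduced.

\subsection{Specialisation}

Let $\Lambda'$ be a finite extension of $\Lambda$ with uniformiser $\pi'$. We only use the topology of $\Gr_m(X_{\Lambda'})$, so we replace it by its perfection. Its points over a perfect $\kk$-algebra $B$ are the $\Lambda$-morphisms from $\Spec(W(B)\otimes_W\Lambda'/\pi'^{m+1})$ to $X$. For $Z\subset Y$ closed, we write $\Gr_m(X_{\Lambda'};Z)$ for the inverse image of $Z$.

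\begin{prop}\label{prop-spec}
We have $\dim\Gr_m(X_{\Lambda'};Z)\leq\dim J_m(Y;Z)$. If the ramification index of $\Lambda'$ over $\Lambda$ is larger than $m$, then $\Gr_m(X_{\Lambda'})\simeq J_m(Y)$.
\end{prop}

\begin{proof}
Consider the morphism $\psi:J_m(X)\to J_m(\Spec\Lambda)$. By Lemma \ref{lem-reg}, the digits of $\pi$ identify its target with $\A^m$. Its fiber over $0$ is $J_m(Y)$. The pair $(\Lambda',\pi')$ is an arc of $\Spec\Lambda$. Let $\xi$ be its $m$-jet. For the corresponding $\alpha\in\kk^m$, the ring $R_m(\alpha)$ over $B$ is $W(B)\otimes_W\Lambda'/\pi'^{m+1}$. Hence $\psi^{-1}(\xi)=\Gr_m(X_{\Lambda'})$. If the ramification index is larger than $m$, then $\xi=0$. This proves the second assertion.

The restriction of $\psi$ to $J_m(X;Z)$ is $\A^1$-equivariant. The local dimension of its fibers is thus constant on $\mathbb{G}_m$-orbits, and it is upper semicontinuous on the source. Since the closure of every orbit meets $\psi^{-1}(0)$, the first assertion follows.
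\end{proof}

\subsection{Irreducibility and equidimensionality}

\begin{thm}\label{thm-green}
The following are equivalent.
\begin{enumerate}
\item The pair $(X,Y)$ is log canonical along $Y$.
\item The scheme $Y$ is log canonical.
\item For all $m$ and all $\Lambda'$, the scheme $\Gr_m(X_{\Lambda'})$ is equidimensional.
\end{enumerate}
If $Y$ is irreducible, the same holds with ``purely log terminal'', ``canonical'' and ``irreducible'' respectively.
\end{thm}

\begin{proof}
Set $\varepsilon=0$ for the first statement and $\varepsilon=1$ for the second. All log discrepancies involved are integers. So (1) and (2) mean that $\mld_Z(X,\cO_X(-Y))\geq\varepsilon$ and $\mld_Z(Y)\geq\varepsilon$ respectively, for all nonempty nowhere dense closed subsets $Z\subset Y$. They are equivalent by Theorem \ref{thm-ia}. By Theorem \ref{thm-formula}, they are also equivalent to
\begin{equation}\label{eq-jets}
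\dim J_m(Y;Z)\leq(m+1)d-\varepsilon\quad\text{for all $m$ and all such $Z$.}
\end{equation}

Locally $X$ is defined by $c$ equations in $\A^{d+c}_\Lambda$. So $\Gr_m(X_{\Lambda'})$ is locally defined by $(m+1)c$ equations in an affine space of dimension $(m+1)(d+c)$, and all its components have dimension at least $(m+1)d$. Over the smooth locus of $Y$ it is a tower of affine bundles of rank $d$ (see \cite{Gr}). This open subset has pure dimension $(m+1)d$, and it is irreducible if $Y$ is.

Assume \eqref{eq-jets}. By Proposition \ref{prop-spec}, the part of $\Gr_m(X_{\Lambda'})$ lying over the singular locus of $Y$ has dimension at most $(m+1)d-\varepsilon$. This gives (3). Conversely, assume (3) and take $\Lambda'$ of ramification index larger than $m$. By Proposition \ref{prop-spec}, the scheme $J_m(Y)$ has dimension $(m+1)d$, and it is irreducible if $\varepsilon=1$. As $J_m(Y;Z)$ is a proper closed subset, we get \eqref{eq-jets}.
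\end{proof}

Condition (2) only involves the special fiber. This has the following consequence, in which no tameness is assumed.

\begin{cor}
Let $\Lambda'$ be any finite extension of $\Lambda$. The pair $(X,Y)$ is log canonical along $Y$ if and only if $(X_{\Lambda'},Y)$ is. For $Y$ irreducible, the same holds for purely log terminal pairs.
\end{cor}

\subsection{Frobenius splitting}

\begin{cor}\label{cor-split}
If $Y$ is locally Frobenius split, then all $\Gr_m(X_{\Lambda'})$ have pure dimension $(m+1)d$. If $Y$ is irreducible and $F$-rational, they are irreducible.
\end{cor}

\begin{proof}
We check condition (2) of Theorem \ref{thm-green} by known arguments. The first one is that of \cite{MS}. By duality, a local splitting is a section of $\omega_Y^{1-p}$. Let $F$ be a divisor over $Y$ with $a(F)\leq-1$. On a model carrying $F$, this section vanishes along $F$ to order at least $2(p-1)\geq p$. The splitting then sends the valuation ring of $F$ into its maximal ideal. This is impossible since it fixes $1$. For the second assertion, an $F$-rational Gorenstein variety is strongly $F$-regular, hence log terminal by \cite{HW}. Its log discrepancies are positive integers, so it is canonical.
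\end{proof}

\section{Examples}

We close with three examples. The first shows that ramified extensions are needed in Theorem \ref{thm-green}.

\begin{example}\label{ex-cusp}
Let $X\subset\A^2_W$ be defined by $y^2=x^3+p$. No point of $X(W/p^2)$ reduces to the origin, which is the only singular point of $Y$. So $\Gr_m(X)$ is irreducible for all $m$. However $Y$ is a cuspidal curve and is not log canonical.
\end{example}

\begin{example}\label{ex-fermat}
Let $X\subset\A^N_\Lambda$ be defined by $y_1^{p+1}+\dots+y_N^{p+1}=\pi h$, where $h$ is any polynomial. The blow-up of the vertex of $Y$ is smooth, and its exceptional divisor is smooth with log discrepancy $N-p-1$. For $N>p+1$, the variety $Y$ is therefore canonical. Hence $(X,Y)$ is purely log terminal along $Y$ and all Greenberg transforms of $X$ are irreducible. The equation of $Y$ lies in $(y_1^p,\dots,y_N^p)$, so $Y$ is not Frobenius split at the vertex, by Fedder's criterion.
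\end{example}

\begin{example}
Let $P\in\Lambda[T]$ be monic of degree $n$ and congruent to $T^n$ modulo $\pi$. Let $X$ be the scheme of $n\times n$ matrices with characteristic polynomial $P$. Its special fiber is the nilpotent cone, an $F$-regular complete intersection of dimension $n^2-n$ (see \cite{JPS}). By Corollary \ref{cor-split}, the matrices over $\Lambda/\pi^{m+1}$ with characteristic polynomial $P$ form an irreducible variety of dimension $(m+1)(n^2-n)$.
\end{example}

\begin{thebibliography}{99}

\bibitem{AA} Aizenbud, A., Avni, N., \textit{Counting points of schemes over finite rings and counting representations of arithmetic lattices}. Duke Math. J. {\bf 167} (2018), 2721--2743.

\bibitem{Bando} Bando, K., \textit{Derived Satake category and affine Hecke category in mixed characteristics}. Preprint, 2023.

\bibitem{BMP1} Bhatt, B., Ma, L., Patakfalvi, Z., Schwede, K., Tucker, K., Waldron, J., Witaszek, J., \textit{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}. Publ. Math. IH\'ES {\bf 138} (2023), 69--227.

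\bibitem{BMP2} \bysame, \textit{Perfectoid pure singularities}. Preprint, 2024.

\bibitem{BLR} Bosch, S., L\"utkebohmert, W., Raynaud, M., \textit{N\'eron models}. Springer, 1990.

\bibitem{EM} Ein, L., Musta\c{t}\u{a}, M., \textit{Inversion of adjunction for local complete intersection varieties}. Amer. J. Math. {\bf 126} (2004), 1355--1365.

\bibitem{EMY} Ein, L., Musta\c{t}\u{a}, M., Yasuda, T., \textit{Jet schemes, log discrepancies and inversion of adjunction}. Invent. Math. {\bf 153} (2003), 519--535.

\bibitem{Gr} Greenberg, M.~J., \textit{Schemata over local rings, I and II}. Ann. of Math. {\bf 73} (1961), 624--648, and {\bf 78} (1963), 256--266.

\bibitem{HW} Hara, N., Watanabe, K.-i., \textit{$F$-regular and $F$-pure rings vs.\ log terminal and log canonical singularities}. J. Algebraic Geom. {\bf 11} (2002), 363--392.

\bibitem{IR} Ishii, S., Reguera, A.~J., \textit{Singularities in arbitrary characteristic via jet schemes}. Hodge theory and $L^2$-analysis, Adv. Lect. Math. 39, International Press, 2017, 419--449.

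\bibitem{JPS} Jeffries, J., Pandey, V., Singh, A.~K., \textit{The variety of nilpotent matrices is $F$-regular}. Preprint arXiv:2607.13787.

\bibitem{Ko} Koll\'ar, J., \textit{Singularities of the minimal model program}. Cambridge Tracts in Mathematics 200, Cambridge University Press, 2013.

\bibitem{MSTWW} Ma, L., Schwede, K., Tucker, K., Waldron, J., Witaszek, J., \textit{An analogue of adjoint ideals and PLT singularities in mixed characteristic}. J. Algebraic Geom. {\bf 31} (2022), 497--559.

\bibitem{MS} Mehta, V.~B., Srinivas, V., \textit{Normal $F$-pure surface singularities}. J. Algebra {\bf 143} (1991), 130--143.

\bibitem{Mu} Musta\c{t}\u{a}, M., \textit{Jet schemes of locally complete intersection canonical singularities}. With an appendix by D. Eisenbud and E. Frenkel. Invent. Math. {\bf 145} (2001), 397--424.

\bibitem{Sebag} Sebag, J., \textit{Int\'egration motivique sur les sch\'emas formels}. Bull. Soc. Math. France {\bf 132} (2004), 1--54.

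\bibitem{Serre} Serre, J.-P., \textit{Une ``formule de masse'' pour les extensions totalement ramifi\'ees de degr\'e donn\'e d'un corps local}. C. R. Acad. Sci. Paris {\bf 286} (1978), A1031--A1036.

\bibitem{XZhu} Zhu, X., \textit{Affine Grassmannians and the geometric Satake in mixed characteristic}. Ann. of Math. {\bf 185} (2017), 403--492.

\bibitem{ZZhu} Zhu, Z., \textit{Log canonical thresholds in positive characteristic}. Math. Z. {\bf 287} (2017), 1235--1253.

\end{thebibliography}
\end{document}
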